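\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{set}[theo]{Setting}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\KL}{\mathsf{D}}
\newcommand{\slots}{\operatorname{sl}}

\title{The Oberwolfach problem for factors of logarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $K_n$ has a decomposition into any prescribed regular spanning graphs whose degrees add up to $n-1$ and are at most $(1-o(1))\log n$, and that this fails if degrees up to $(2+o(1))\log n$ are allowed. The case of bounded degrees settles a conjecture of Glock, Joos, Kim, K\"uhn and Osthus.
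\end{abstract}

\section{Introduction}

Ringel's Oberwolfach Problem of 1967 asks for a schedule of meals at round tables in which any two diners are neighbours exactly once, that is, for a decomposition of $K_n$ into copies of a given two-factor. It was solved for large $n$ by Glock, Joos, Kim, K\"uhn and Osthus \cite{GJKKO} and by Keevash and Staden \cite{KS}. Both papers ask what happens when a diner may have more than two neighbours.

\medskip
\noindent{\bf Conjecture (Glock, Joos, Kim, K\"uhn and Osthus).}
Let $n$ be large in terms of $\Delta$. Then $K_n$ decomposes into any regular $n$-vertex graphs whose degrees are at most $\Delta$ and add up to $n-1$.
\medskip

We prove this conjecture with $\Delta$ growing logarithmically in $n$. All logarithms are natural.

\begin{theo}\label{main}
For every $\eps>0$ there is $n_0$ such that the following holds for $n\ge n_0$. Let $F_1,\dots,F_t$ be graphs on $n$ vertices, where $F_i$ is $r_i$-regular, $r_i\le(1-\eps)\log n$ and $\sum_i r_i=n-1$. Then $K_n$ can be decomposed into copies of $F_1,\dots,F_t$.
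\end{theo}

A counting argument shows that the bound on the degrees is within a factor of two of the truth.

\begin{theo}\label{upper}
For every $\eps>0$ and all large $n$ there are regular graphs on $n$ vertices, with degrees at most $(2+\eps)\log n$ that add up to $n-1$, into which $K_n$ cannot be decomposed.
\end{theo}

Earlier exact results need the degrees to be bounded, and also restrict the structure of the graphs. In \cite{GJKKO}, $\Omega(n)$ of the graphs are copies of one two-factor and the others are separable. In \cite{KS}, all the graphs are two-factors. Ehard and Joos \cite{EJ} require $\Omega(n)$ of the graphs to have $\Omega(n)$ vertices in components of bounded size. None of these results applies to a family of cubic expanders. On the other hand, \cite{KS} and \cite{EJ} allow a quasirandom host graph, whereas ours is complete.

For bounded degrees, approximate decompositions are well understood. They were obtained by Ferber, Lee and Mousset \cite{FLM} for separable graphs and by Kim, K\"uhn, Osthus and Tyomkyn \cite{KKOT} in general, and Allen, B\"ottcher, Hladk\'y and Piguet \cite{ABHP} treat graphs of bounded degeneracy. In such arguments the unused edges resemble a random graph. A random graph of density $p$ has on average at most $n!\,p^{rn/2}$ copies of a given $r$-regular spanning graph, which is $o(1)$ if $r=c\log n$ and $p\le e^{-2/c}$. In our range of degrees one therefore expects this approach to stop with a constant fraction of the edges uncovered. We replace it by an entropy argument that leaves only a polynomially small fraction.

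\medskip
\noindent{\bf Notation.}
We fix $\eps\in(0,1)$, take $n$ large and put $r=(1-\eps)\log n$. We call the $F_i$ \emph{guests} and assume that all $r_i\ge1$, so $(n-1)/r\le t<n$.

We write $\tO(f)$ for a quantity of absolute value at most $f\log^C n$, where $C$ depends only on $\eps$ and on the implied constants in any hypotheses. An event holds \emph{whp} if it has probability at least $1-n^{-C}$, where the constant $C$ can be made as large as we wish by enlarging the implied constants. Thus we may take union bounds over polynomially many such events.

We write $\Ent$ for entropy, $\Inf$ for mutual information, $\KL(\cdot\|\cdot)$ for relative entropy and $\mc L$ for the law of a random variable. We write $\sigma_Y$ for the restriction of a function $\sigma$ to $Y$.

\section{Overview of the proof}\label{sec:over}

We regard an embedding of the guests as a colouring of their vertices by the vertices of $K_n$. Like Ehard and Joos \cite{EJ}, we embed all guests together, using one batch of $N$ colours at a time. Consider the last batch, and suppose that all degrees equal $r$. Each guest has $N$ vertices left, and almost all of their neighbours are already coloured. The vertices given any one colour must have disjoint sets of neighbouring colours. If these sets were independent and uniformly random, then a given assignment would succeed with probability about $e^{-r}$ per vertex, while there are about $N/e$ choices per vertex. So solutions should exist when $e^r$ is much smaller than $N$.

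We confirm this by comparison with a \emph{planted model}, in which one chooses the solution first and then neighbouring colours that fit it. This device is familiar from random constraint satisfaction \cite{ACO} and from the proof of the spread lemma in \cite{MNSZ}.

The main difficulty is that the guests are fixed, so the input to a batch is only as random as the earlier batches have made it. However, each batch sees only a sparse part of each earlier batch. We show that a sparse part of a planted solution is almost independent of the input to its own batch. Hence the input to each batch has almost full entropy, and can be coupled with a planted input that differs from it in few places. We solve the planted instance in place of the true one. This causes a few collisions, but it ensures that errors are not passed on to later batches. Sections \ref{sec:col} to \ref{sec:plant} carry out this argument.

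For the exact decomposition we split the host vertices into a large set $A$, a small set $W$ and a much smaller set $U$. Guest vertices involved in collisions are moved to $U$, where we make room by removing stars prepared for this purpose (section \ref{sec:approx}). We then cover every pair not inside $W$ exactly once (section \ref{sec:exact}), in the spirit of iterative absorption \cite{BKLO}. The pairs left inside $W$ form a graph whose degrees are known in advance. In section \ref{sec:abs} we glue small pieces of guests into a structure that can cover any graph with these degrees. It plays the role of the omni-absorbers of Delcourt and Postle \cite{DP}, and as in \cite{K3} it is built from a bounded solution of an integer relaxation.

We use the following parameters throughout:
\[
\omega=n^{-\eps/10^4},\quad \mu=\omega^{24},\quad \eta=\mu^3,\quad \delta=\mu^9,\quad \rho=\mu^{19},\quad \zeta=\mu^{20},\quad \tau=\mu^{40},\quad N=\lceil\zeta n\rceil .
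\]
Note that $\tau\ge n^{-.1}$ and $\tau^3\zeta\ge n^{-\eps/2}$.

We end this section with our tools. We use Hoeffding's inequality \cite{Ho}, both for independent sums and for sampling without replacement, and the Gibbs inequality
\begin{equation}\label{gibbs}
\E_\lambda g-\KL(\lambda\|\nu)\le\log\E_\nu e^g .
\end{equation}

\begin{lemma}[Marton \cite{Ma}]\label{marton}
Let $\nu$ be a product probability measure on a product of $M$ finite sets. Any probability measure $\lambda$ on this product can be coupled with $\nu$ so that the expected number of differing coordinates is at most $\sqrt{M\,\KL(\lambda\|\nu)}$.
\end{lemma}

The next lemma is a case of the lopsided local lemma of Erd\H os and Spencer \cite{ES}. For several permutations see \cite{HS}, whose criterion holds here when each event is weighted by twice its probability.

\begin{lemma}\label{lll}
Consider independent uniformly random bijections between finite sets, with all domains and ranges regarded as disjoint. Consider bad events, each of which prescribes the images of at most four elements. Suppose that for each element of a domain or range, the bad events mentioning it have total probability at most $1/32$. Then some outcome avoids all bad events.
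\end{lemma}

It implies the following variant of the packing theorem of Sauer and Spencer \cite{SS}, where the total probability for each element is at most $rd/(s-1)+rd/s$.

\begin{lemma}\label{pack}
Let $F$ and $G$ be graphs on $s\ge100rd$ vertices with $\Delta(F)\le r$ and $\Delta(G)\le d$, where $d\ge1$. Suppose that some pairs in $V(F)\times V(G)$ are forbidden, with each vertex in at most $rd$ of them. Then some bijection $V(F)\to V(G)$ uses no forbidden pair and maps no edge to an edge.
\end{lemma}

\section{Random colourings}\label{sec:col}

Our colourings will satisfy two kinds of constraint exactly: vertices of one guest get different colours, and so do the neighbours of one vertex of $W$. As in \cite{K2,KS}, we encode the first kind by a hub for each guest. We encode the second by anchors.

\begin{defn}\label{def:system}
Let $n^{.9}\le q\le2n$. A \emph{$q$-system} consists of a set $X$ of \emph{items} and at most $2n$ \emph{points}, each of which is a \emph{hub} or an \emph{anchor}. Each item lies at between $1$ and $\tO(1)$ points, and at most $q$ items lie at each point. Each item is designated \emph{plain}, \emph{linked} or \emph{special}. A plain item lies at one hub and no other point. A linked item lies at one hub, one anchor and no other point. We require that
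\begin{enumerate}
\item each hub has $\tO(\omega q)$ non-plain items and each anchor has $\tO(\omega q)$ special items,
\item a hub and an anchor have $\tO(1)$ linked items in common,
\item either there are no anchors, or there are $\tO(\omega q)$ anchors and every special item lies at an anchor.
\end{enumerate}
A colouring $\sigma$ of $X$ with $q$ colours is \emph{proper} if items sharing a point have different colours.
\end{defn}

We write $C_v=\sigma^{-1}(v)$, so $|C_v|\le2n$. Given colours $v\ne v'$, join two items of $C_v\cup C_{v'}$ if they share a point. The components of this graph are the \emph{$vv'$-chains}, or Kempe chains. Swapping $v$ and $v'$ on a chain keeps the colouring proper. So if $\sigma$ is a uniformly random proper colouring, then given all other classes, the $vv'$-chains take their two colourings uniformly and independently.

We call $v'\ne v$ \emph{easy} for $x\in C_v$ if the $vv'$-chain of $x$ contains, apart from $x$, no special item and no non-plain item of colour $v$.

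\begin{lemma}\label{spread}
Every $q$-system has the following properties.
\begin{enumerate}
\item There is a proper colouring.
\item In any proper colouring, all but $\tO(\omega q)$ colours are easy for any given item.
\item A uniformly random proper colouring gives any $j\le\sqrt n$ items prescribed colours with probability at most $(2/q)^j$. This remains true given the classes of two colours that are not among those prescribed.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that a hub is \emph{blocked} in colour $v$ if it has a non-plain item of colour $v$. If there are anchors then $\tO(\omega q)$ hubs are blocked in each colour, by Definition \ref{def:system}.iii. So each anchor has $\tO(\omega q)$ linked items whose hub is blocked in a given colour.

For (i), colour the special items greedily. Then for each anchor in turn, match its linked items to the colours it has not used, of which there are at least $q/2$. Each item and each colour is in $\tO(\omega q)$ forbidden pairs, so Hall's theorem applies. Finally colour the plain items, one hub at a time.

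For (ii), let $x\in C_v$. Exclude the colours of the special items at anchors of $x$, of the non-plain items at hubs of $x$, and of the linked items at anchors of $x$ whose hub is blocked in colour $v$. For any other $v'\ne v$, the chain consists of $x$, the items of colour $v'$ at points of $x$, which are plain or linked, and plain items of colour $v$ at the hubs of these linked items.

For (iii), condition on the colours of a set $T$ of at most $\sqrt n$ items, and on the two classes if these are given. Let $x\notin T$ and consider a colouring with $\sigma(x)=v$. In addition to the colours excluded above, exclude the two given colours, the colours of $T$, and the colours of linked items at anchors of $x$ that share a hub with an item of $T$. At least $q/2$ colours $v'$ remain, and for each of them swapping the chain of $x$ respects the conditioning. The new colouring determines $v'$ and the old colouring. So $\sigma(x)=v$ has conditional probability at most $2/q$.
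\end{proof}

\begin{lemma}\label{conc}
Let $\sigma$ be a uniformly random proper colouring of a $q$-system.
\begin{enumerate}
\item Whp every chain has $\tO(1)$ items.
\item Let $f$ give each item a weight in $[0,\tO(1)]$. Then whp $f(C_v)=f(X)/q\pm n^{.6}$ for all $v$. The same holds for all $v\ne a$ if $f$ depends on one class $C_a$.
\item Let $V'\sub A'$ be sets of colours. Give each class with colour in $A'$ a weight in $[0,\tO(1)]$, by a rule that is unaffected by permuting the colours in $A'$. Then whp the weight of $V'$ is within $n^{.6}$ of $|V'|/|A'|$ times the weight of $A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In an induced path of a chain, the internal items are non-plain and consecutive steps use different points. A step to a non-plain item can be made in $\tO(q)$ ways, and in only $\tO(\omega q)$ ways unless it passes through an anchor to a linked item. In that case the next step passes through a hub. So there are at most $4n^2\,\tO(\omega q^2)^j$ possible sequences of $2j+1$ consecutive internal items. Each is coloured alternately with probability at most $q^2(2/q)^{2j+1}$. Taking $j$ to be a large constant, whp all chains have bounded diameter. They have maximum degree $\tO(1)$, so (i) holds.

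Given all other classes, $f(C_v)-f(C_{v'})$ is a sum of at most $4n$ independent symmetric terms, one for each chain. By (i) and Hoeffding's inequality, whp it is $\tO(\sqrt n)$. Averaging over $v'$, or over $v'\ne a$, gives (ii).

The law of $\sigma$ is invariant under permuting $A'$, so (iii) is Hoeffding's inequality for sampling without replacement.
\end{proof}

\section{The algorithm}\label{sec:alg}

Here and in the next two sections we work in the following setting.

\begin{set}\label{set}
Let $A$ and $U$ be disjoint sets of colours, of sizes divisible by $N$, with $n/2\le|A|\le2n$ and $\mu n\le|U|\le2\mu n$. Let $X_A$ be an $|A|$-system and $X_U$ a $|U|$-system with the same hubs. Let $H$ be a graph on $X_A\cup X_U$ of maximum degree $\tO(1)$, in which plain items have degree at most $r$, the ends of each edge share a hub, $X_U$ is independent, and
\[ 2e_H(X_A)\le|A|^2,\qquad e_H(X_A,X_U)\le|A||U|. \]
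Some special items that are isolated in $H$ are called \emph{blanks}.
\end{set}

By a colouring we now mean a proper colouring of $X_A$ by $A$ together with one of $X_U$ by $U$. Let $\pi$ be the uniform distribution on colourings. The \emph{defect} of $\sigma$ is the least number of edges of $H$ whose deletion makes $xy\mapsto\{\sigma(x),\sigma(y)\}$ injective.

\begin{theo}\label{approx}
In Setting \ref{set} there is a random colouring of expected defect $\tO(\delta n^2)$ in which each single colour class has the same law as under $\pi$, and so does the colouring of the set of all blanks.
\end{theo}

Order the colours with $A$ first, and cut them into \emph{batches} $V_1,\dots,V_m$ of $N$ consecutive colours. Let $A_j=A\cap(V_1\cup\dots\cup V_{j-1})$ and $n_j=|A_j|$. Call $j$ \emph{active} if $n_j\ge\sqrt\zeta\,n$. For a colouring $\sigma$ put
\[ X_j=\sigma^{-1}(V_j),\qquad \sigma_j=\sigma_{X_j},\qquad \Sigma_j=(X_j,\dots,X_m), \]
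and let $b_j$ be the restriction of $\sigma_j$ to the blanks. Under $\pi$, given $\Sigma_1$, the $\sigma_j$ are independent uniformly random proper colourings of $X_j$ by $V_j$.

A \emph{slot} of batch $j$ is a pair $(x,y)$ with $xy\in H$, $x\in X_j$ and $y\notin X_j\cup\dots\cup X_m$. It \emph{starts} at $x$ and \emph{ends} at $y$. Let $Y_j\sub X_A$ be the set of ends of these slots. The slots and $Y_j$ are determined by $\Sigma_j$. An \emph{input} for batch $j$ is a function from its slots to $A_j$, and $\nu_j$ is the uniform distribution on inputs. The \emph{true input} is $S_j(x,y)=\sigma(y)$. For $C\sub X_j$ let $\slots(C)$ be the set of slots starting in $C$; if there are more than $n_j$ of them we keep only the first $n_j$, in some fixed order of all pairs of items.

In the \emph{planted model} for an active batch $j$ we sample $\sigma$ from $\pi$, and then choose $S'_j$ uniformly among the inputs that are injective on $\slots(C_v)$ for every $v\in V_j$.

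\subsection{Formal statement of the algorithm}

Sample $\Sigma_1$ according to its law under $\pi$. Then do the following for $j=1,\dots,m$, using fresh randomness at each step.
\begin{enumerate}
\item Sample $b_j$ from its law under $\pi$ given $X_j$. If $j$ is not active, sample $\sigma_j$ from its law under $\pi$ given $(X_j,b_j)$ and go on to the next batch.
\item Couple the law of $S_j$ given $\Sigma_j$ in the algorithm with the law of $S'_j$ given $(\Sigma_j,b_j)$ in the planted model, so as to minimise the expected number of slots on which they differ. Sample $S'_j$ from this coupling, given the actual value of $S_j$.
\item Sample $\sigma_j$ from its law in the planted model given $(\Sigma_j,b_j,S'_j)$.
\end{enumerate}

Given $\Sigma_j$, the variable $b_j$ is independent of all earlier choices, and so of $S_j$. Hence $(\Sigma_j,\sigma_j,S'_j)$ has the same law in the algorithm as in the planted model. In particular, each $(\Sigma_j,\sigma_j)$ has the same law as under $\pi$, and by step (i) so does $(\Sigma_1,b_1,\dots,b_m)$. To prove Theorem \ref{approx} it remains to bound the defect.

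\section{Analysis I: the uniform colouring}\label{sec:unif}

In this section $\sigma$ has law $\pi$. We call a colouring \emph{good} if it satisfies the conclusion of the next lemma.

\begin{lemma}\label{good}
There is $K=\tO(1)$ with $K\ge\max(\Delta(H),1)$ such that whp the following hold for all active $l$, all $v\in V_l$, and $Y=\emptyset$ or $Y=Y_j\cap X_l$ with $j>l$.
\begin{enumerate}
\item $|C_v\cap Y|\le K\rho n$. At most $n_l+n^{.7}$ slots start in $C_v$, and at most $K\omega n_l$ of them start at items that are non-plain or in $Y$.
\item Suppose $V'=\{u\in V_l:u\ge v\}$ has size at least $\tau N$. Then each item of $X_l$ has at least $|V'|/2$ easy colours in $V'$, and each hub has at most $|V'|/2$ items with colour in $V'$ that are non-plain or in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{spread}.iii, the expected number of matchings of size $k=\lceil\log n\rceil$ in $H$ between two given classes is at most $4^k/k!$. So whp any two classes are joined by $\tO(1)$ edges. By Lemma \ref{conc}.ii, whp each class $C_v$ sends at most $|A|+n^{.6}$ edges to $X_A$, of which $\tO(\omega n)$ start at non-plain items. Weight the other classes by the number of these edges that they receive. Lemma \ref{conc}.iii shows that at most $n_l+n^{.7}$ slots start in $C_v$, of which $\tO(\omega n_l)$ start at non-plain items. In the same way, for $v\in A$,
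\[ |C_v\cap Y_j|\le e_H(C_v,X_j)=\tO(nN/|U|)=\tO(\rho n). \]
For $v\in U$ we have $Y=\emptyset$. As $\tO(\rho n)<\omega n_l$, this proves (i).

For (ii), each item has $\tO(\omega q)$ colours that are not easy and each hub has $\tO(\omega q)$ non-plain items, where $q$ is $|A|$ or $|U|$. Each hub has at most $N$ items in $X_j$, and so has $\tO(N)$ plain items with a neighbour in $X_j$. Now apply Lemma \ref{conc}.iii, taking $A'=A\sm V_j$ for the last count.
\end{proof}

Next we show that under $\pi$ the true inputs have almost full entropy.

\begin{lemma}\label{prior}
For each active $j$ we have
\[ \Ent(\sigma_{Y_j}\mid\Sigma_j)\ge\E|Y_j|\log n_j-\tO(\rho^2n^2)
\quad\text{and}\quad
\Ent(\sigma_{Y_j}\mid\Sigma_1)\ge\E|Y_j|\log N-\tO(\rho^2n^2). \]
\end{lemma}

\begin{proof}
For distinct $v,v'\in A_j$, let $z(v,v')$ be the number of ordered pairs of distinct items of $Y_j$ in a common $vv'$-chain. We claim that $\E z(v,v')=\tO(\rho^2n)$. By Lemma \ref{spread}.iii, on average $C_v\cup C_{v'}$ contains $\tO(1)$ pairs with a common neighbour in $H$. By Lemma \ref{conc}.i, whp $\tO(n)$ pairs lie in a common chain. Given $C_v$ and $C_{v'}$, a pair with no common neighbour lies in $Y_j$ with probability $\tO(\rho^2)$, by Lemma \ref{spread}.iii. This proves the claim.

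Now fix $\Sigma_j$ and $y\in Y_j$, and write $Z=\sigma_{Y_j\sm\{y\}}$. Choose $v'\in A_j$ uniformly at random and swap the $\sigma(y)v'$-chain of $y$, doing nothing if $v'=\sigma(y)$. This preserves the law of $\sigma$, and gives $y$ a uniform colour independent of the old value of $Z$. Let $p_y$ be the probability that $Z$ changes. Then the total variation distance of $\mc L(\sigma(y)\mid Z)$ from uniform is at most $p_y$ on average.

A distribution on $M$ points at distance $d$ from uniform has entropy at least $\log M-d(1+\log M)$, as $p\log(Mp)\le(p-1/M)(1+\log M)$ for $1/M\le p\le 1$. By the chain rule, the loss in the first inequality is therefore at most $(1+\log n_j)\,\E\sum_yp_y$, where
\[ \E\sum_yp_y\le n_j^{-1}\sum_{v\ne v'}\E z(v,v')=\tO(\rho^2n^2). \]
For the second inequality we fix $\Sigma_1$ and choose $v'$ in the batch of $\sigma(y)$. The factor $n_j^{-1}$ becomes $N^{-1}$ and the sum has at most $Nn_j$ terms, so the same bound holds.
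\end{proof}

\section{Analysis II: the planted model}\label{sec:plant}

The next lemma says that a planted input is close to uniform even when a sparse part of the solution is known. This is the only place where we need more than $r=O(\log n)$.

\begin{lemma}\label{plant}
Let $l$ be active, and let $Y=\emptyset$ or $Y=Y_j\cap X_l$ for some $j>l$. In the planted model for batch $l$, let $\mc F=(\Sigma_l,b_l,\sigma_Y)$. Then
\[ \E\,\KL\big(\mc L(S'_l\mid\mc F)\,\big\|\,\nu_l\big)=\tO(\rho^2n^2N/n_l). \]
\end{lemma}

\begin{proof}
Write $S=S'_l$. For $0\le k\le n_l$ put $a_k=\prod_{i<k}(1-i/n_l)^{-1}$. As $-\int_0^x\log(1-y)\,dy\le x^2$ on $[0,1]$, we have $\log a_k\le k^2/n_l$. For $C\sub X_l$, let $\ell(C,S)=a_{|\slots(C)|}$ if $S$ is injective on $\slots(C)$, and $\ell(C,S)=0$ otherwise. Then $\ell(C,\cdot)$ has mean $1$ under $\nu_l$, and given $\sigma$ the density of $S$ with respect to $\nu_l$ is $\prod_{v\in V_l}\ell(C_v,S)$.

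Let $\mc F_v$ consist of $\mc F$ and the classes $C_u$ with $u\in V_l$ and $u<v$. By the chain rule, the quantity to be bounded is $\sum_{v\in V_l}D_v$, where
\[ D_v=\E\log\ell(C_v,S)-\Inf(C_v;S\mid\mc F_v). \]
Always $D_v\le2n$. As $\tau\le\rho^2$, it suffices to show that $D_v=\tO(\tau n+\rho^2n^2/n_l)$ whenever $V'=\{u\in V_l:u\ge v\}$ has size at least $\tau N$.

\medskip\noindent{\bf Reduction to an overlap.}
Let $\sigma'$, with classes $C'_u$, be a new sample from $\pi$ given $\mc F_v$, conditionally independent of $(\sigma,S)$. Let $\mc G$ be the family of sets $C$ with $\Prob(\sigma\text{ is good}\mid\mc F_v,C_v=C)\ge1/2$. By Markov's inequality, whp $C_v\in\mc G$. Given $(\mc F_v,S)$, we apply \eqref{gibbs} to the laws of $C_v$ and $C'_v$, with $g=\log\ell(\cdot,S)$ on $\mc G$ and $g=0$ elsewhere. With the definition of $\mc G$ and Jensen's inequality this gives
\[ D_v\le1+\E\log\big(1+2\,\E[1_{\sigma'\text{ good}}\,\ell(C'_v,S)\mid\sigma]\big). \]
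Let $k_u=|\slots(C'_v)\cap\slots(C_u)|$ for $u\in V_l$, so $\sum_uk_u\le n_l$. Given $\sigma$ and $\sigma'$, the restriction of $S$ to $\slots(C'_v)$ has density at most $\prod_ua_{k_u}$ with respect to the uniform distribution. Hence
\begin{equation}\label{overlap}
D_v\le1+\E\log\big(1+2\,\E[1_{\sigma'\text{ good}}\,e^\Phi\mid\sigma]\big),\qquad\text{where }\ \Phi=\sum_uk_u^2/n_l .
\end{equation}
As $\Phi\le2n$, the colourings $\sigma$ that are not good contribute $o(1)$. From now on we fix a good $\sigma$, and all probabilities refer to $\sigma'$.

Let $\mc B$ be the set of $u$ with $k_u\ge\tau n_l$. Then $|\mc B|\le1/\tau$, and the other colours contribute at most $\tau n_l$ to $\Phi$. Let $B=\bigcup_{u\in\mc B}C_u$. Let $f_0$ count the plain items of $(C'_v\cap B)\sm Y$, and let $f_1$ count the other items of $C'_v\cap B$ that are not blanks. Let $h_u$ be the contribution to $k_u$ of the items that are non-plain or in $Y$. Then $h_u\le K\omega n_l$, so
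\[ k_u^2=h_u^2+(k_u-h_u)(k_u+h_u)\le h_u^2+(1+K\omega)n_l(k_u-h_u). \]
Also $\sum_{u\in\mc B}h_u\le Kf_1$ and $\sum_{u\in\mc B}(k_u-h_u)\le rf_0$. Therefore
\begin{equation}\label{phi}
\Phi\le\tau n_l+(1+K\omega)rf_0+\psi(f_1),\qquad\text{where }\ \psi(f)=K^2\min(\omega f,\,f^2/n_l).
\end{equation}
There are at most $(N+1)^{1/\tau}\le e^{\tau n}$ possible sets $\mc B$. We will sum over them, so we now treat $\mc B$ and $B$ as fixed.

\medskip\noindent{\bf Plain items.}
Condition also on the colours of the non-plain items under $\sigma'$. At each hub, the items of $X_l$ whose colours remain unknown are then coloured by a uniformly random injection into the unused colours of $V'$, independently for different hubs. The number of unused colours is determined by $\mc F_v$, so is at least $|V'|/2$ as $\sigma$ is good. Each hub has at most $1/\tau$ items of $B$. Thus
\begin{equation}\label{f0}
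\E\,n^{(1-\eps/2)f_0}\le\Big(1+\frac{2n^{1-\eps/2}}{\tau|V'|}\Big)^{2n}\le e^{4\tau n},
\end{equation}
using $|V'|\ge\tau\zeta n$ and $n^{-\eps/2}\le\tau^3\zeta$.

\medskip\noindent{\bf Other items.}
We claim that for $k\ge k_0:=200K\rho n$ we have
\begin{equation}\label{f1}
\Prob(\sigma'\text{ is good and }f_1=k)\le Ne^{-k/40}.
\end{equation}
Suppose this event holds. At least $k/2$ of the items counted by $f_1$ are non-plain, and each has at least $|V'|/2$ easy colours in $V'$. So at least a third of the colours in $V'$ are easy for at least $k/8$ of these items. As $|B|\le2n/\tau$, at most $1/(\tau\rho)<|V'|/3$ colours $u$ have $|C'_u\cap B|>k/100$. Thus some $u\in V'$ is easy for $k/8$ of the items and has $|C'_u\cap B|\le k/100$.

Call a $vu$-chain \emph{free} if it contains no blank and no item of $Y$. By the definition of easy, the chains of our $k/8$ items are distinct and contain no blank. At most $2K\rho n\le k/100$ of them meet $Y$. So at least $k/10$ free chains meet $B$.

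Now fix any $u$. Swapping a free chain preserves $\mc F_v$. Given $\sigma'$ up to such swaps, each free chain meeting $B$ independently puts an item of $B$ into $C'_u$ with probability at least $1/2$. If there are at least $k/10$ such chains, then $|C'_u\cap B|\le k/100$ has probability at most $e^{-k/40}$ by Hoeffding's inequality. Summing over $u$ proves \eqref{f1}.

\medskip
Let $a=1+\eps/4$ and $a'=1+4/\eps$. Using the second term of $\psi$ below $k_0$ and the first above it, \eqref{f1} gives
\[ \E[1_{\sigma'\text{ good}}\,e^{a'\psi(f_1)}]\le\exp(a'K^2k_0^2/n_l)+1 . \]
As $a(1+K\omega)r\le(1-\eps/2)\log n$, we can combine this with \eqref{f0} by H\"older's inequality with exponents $a$ and $a'$. Summing over $\mc B$ and using \eqref{phi}, the inner expectation in \eqref{overlap} is at most $\exp(\tO(\tau n+\rho^2n^2/n_l))$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
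Fix an active $j$. Probabilities and entropies now refer to the algorithm, except that $\Ent_\pi$ refers to $\pi$. For $l<j$ let $Y=Y_j\cap X_l$ and $\mc H_l=(\Sigma_1,\sigma_1,\dots,\sigma_{l-1})$. If $l$ is not active then $\sigma_Y$ is independent of $\mc H_l$ given $\Sigma_l$. If $l$ is active then
\[ \Inf(\sigma_Y;\mc H_l\mid\Sigma_l)\le\Inf(\sigma_Y;\mc H_l\mid\Sigma_l,b_l)\le\Inf(\sigma_Y;S'_l\mid\Sigma_l,b_l)=\tO(\rho^2n^2N/n_l). \]
The first inequality holds as $b_l$ is independent of $\mc H_l$ given $\Sigma_l$. The second holds as $\sigma_l$ is sampled using only $(\Sigma_l,b_l,S'_l)$. The last mutual information is the same as in the planted model, where it is at most the quantity in Lemma \ref{plant}. Since $\sum_lN/n_l=\tO(1)$ over active $l$, we obtain
\[ \Ent(\sigma_{Y_j}\mid\Sigma_1)\ge\sum_{l<j}\Ent(\sigma_{Y_j\cap X_l}\mid\mc H_l)
\ge\sum_{l<j}\Ent_\pi(\sigma_{Y_j\cap X_l}\mid\Sigma_l)-\tO(\rho^2n^2). \]
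The last sum is at least $\Ent_\pi(\sigma_{Y_j}\mid\Sigma_1)$.

Let $\Lambda$ record the batch of each item of $Y_j$. It is determined by $\Sigma_1$, which has the same law as under $\pi$, so $\Ent(\Lambda\mid\Sigma_j)\ge\Ent_\pi(\sigma_{Y_j}\mid\Sigma_j)-\E|Y_j|\log N$. By both parts of Lemma \ref{prior},
\[ \Ent(S_j\mid\Sigma_j)\ge\Ent(\Lambda\mid\Sigma_j)+\Ent(\sigma_{Y_j}\mid\Sigma_1)\ge\E|Y_j|\log n_j-\tO(\rho^2n^2). \]
The number of slots exceeds $|Y_j|$ by at most the number of two-edge paths in $H$ with both ends in $X_j$. This has expectation $\tO(\rho^2n^2)$ by Lemma \ref{spread}.iii. Hence $\E\,\KL(\mc L(S_j\mid\Sigma_j)\|\nu_j)=\tO(\rho^2n^2)$. Lemma \ref{plant} with $Y=\emptyset$ gives the same bound for $\mc L(S'_j\mid\Sigma_j,b_j)$.

Batch $j$ has $\tO(\zeta n^2)$ slots. Couple both laws to $\nu_j$ by Lemma \ref{marton}. By Jensen's inequality, $S_j$ and $S'_j$ differ on average in $\tO(\sqrt\zeta\rho n^2)$ slots. Over all $O(1/\zeta)$ batches this adds up to $\tO(\delta n^2)$.

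Delete the edges of these slots. Delete also the edges of slots omitted from the sets $\slots(C_v)$, which number $O(n^{1.7})$ on average by Lemma \ref{good}.i. Finally delete the edges within a batch or between inactive batches, which number $O(\zeta n^2)$ on average by Lemma \ref{spread}.iii. The remaining edges receive distinct pairs of colours, as each $S'_j$ is injective on each $\slots(C_v)$.
\end{proof}

\section{The absorber}\label{sec:abs}

We return to the guests. In each of them we greedily choose at least $n/\log^{21}n$ vertices at pairwise distance more than $20$, which we call \emph{sites}. We will use $\tO(\omega n)$ sites of each guest, each at most once. When part of a guest is mapped somewhere, its image is understood to include all edges induced by that part.

Our first lemma makes some vertices of a small graph $Q$ interchangeable.

\begin{lemma}\label{kit}
Let $Q$ be a graph and $M$ a nonempty set of $\tO(1)$ vertices of degree one, called \emph{movers}, that meets every edge. Take $g=\lceil100r^2|M|\rceil+1$ guests of the same degree $d$, and a set $P$ of $gd-1$ new vertices. Then we can map part of each guest, lying within distance two of at most $|M|$ sites, injectively to $V(Q)\cup P$, so that the images are edge-disjoint and
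\begin{enumerate}
\item their union induces $Q$ on $V(Q)$, joins every mover to all of $P$, and joins each vertex of $P$ to at most one vertex of $V(Q)\sm M$,
\item each guest has a vertex on each mover, and all neighbours of this vertex are mapped,
\item each guest has at most one vertex on $V(Q)\sm M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use a different guest for each edge $zz'$ of $Q$, where $z\in M$. Map a site $x$ to $z$ and a neighbour $y$ of $x$ to $z'$. Map the other neighbours of $x$, and those of $y$ if $z'\in M$, to vertices of $P$ not used before. Each mover now carries one guest and has $d-1$ neighbours in $P$.

Next consider each mover $z$ in turn. Map a new site of each of the other $g-1$ guests to $z$. Map their $(g-1)d$ neighbours bijectively to the vertices of $P$ not yet joined to $z$, so that no pair is used twice and no guest uses a vertex twice. Each vertex of $P$ is used at most $|M|$ times and each guest uses at most $r|M|$ vertices of $P$. So this is possible by Lemma \ref{pack}, with $r|M|$ as the degree bound.
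\end{proof}

We call this structure a \emph{kit}, and say that it \emph{holds} $Q$. Composing its maps with a permutation of $M$ replaces $Q$ by its permuted copy. This changes no other edge of the union and no guest's set of images, and it moves no vertex that has an unmapped neighbour.

Let $W$ be a set of size $2^h\in[\omega n,2\omega n)$. Identify it with the cube $\{0,1\}^h$, and let $E$ be the set of edges of the cube, oriented arbitrarily. For $e=(u,u')$ and $f=(v,v')$ in $E$ put
\[ [e,f]=uv-uv'+u'v'-u'v . \]
This is a formal sum of unordered pairs, in which we allow loops $uu$.

\begin{lemma}\label{integer}
If $L$ and $L_0$ are graphs on $W$ with the same degree at each vertex, then $L-L_0=\sum_{e,f}c_{ef}[e,f]$ for some integers $c_{ef}$ with $|c_{ef}|\le h$.
\end{lemma}

\begin{proof}
Split the symmetric difference into closed trails that alternate between $L$ and $L_0$. Orient the edges of $L$ along the trails with weight $1$, and those of $L_0$ against the trails with weight $-1$. This gives a matrix $M\in\{0,\pm1\}^{W\times W}$ with zero row and column sums. Let $\partial:\mathbb R^E\to\mathbb R^W$ send $(u,u')$ to $u-u'$. It suffices to solve $(\partial\otimes\partial)c=M$ in integers with $\|c\|_\infty\le h$.

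Given $x\in\mathbb R^W$, average it along each direction of the cube in turn, and record the amount moved along each edge. This defines a linear map $T:\mathbb R^W\to\mathbb R^E$ with $\|Tx\|_\infty\le\|x\|_\infty$, such that $\partial Tx=x$ whenever $x$ has sum zero. So $c^*=(T\otimes T)M$ is a real solution with $\|c^*\|_\infty\le1$. There is also an integer solution $c^0$, as $M=\sum_{u,v}M_{uv}(u-o)\otimes(v-o)$ for any vertex $o$ and the cube is connected.

The difference $c^*-c^0$ lies in $\ker\partial\otimes\mathbb R^E+\mathbb R^E\otimes\ker\partial$. It is thus a real combination of the vectors $z\otimes f$ and $e\otimes z$, where $z$ runs over the signed $4$-cycles of the cube. Each coordinate occurs in $2(h-1)$ of these vectors. Round the coefficients to the nearest integers and add $c^0$. The result is an integer solution within $h-1$ of $c^*$ in every coordinate.
\end{proof}

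\begin{lemma}\label{absorber}
Let $L_0$ be a graph on $W$, and let $W_1,\dots,W_t\sub W$ with each vertex in at most $\omega n$ of them. There are a set $X_0$ disjoint from $W$, sets $D_i\sub V(F_i)$ lying within distance two of $\tO(\omega n)$ unused sites, and injections $\alpha_i:D_i\to X_0\cup(W\sm W_i)$ whose images cover $X_0$, such that the following hold.
\begin{enumerate}
\item The graphs $\alpha_i(F_i[D_i])$ are edge-disjoint, and their union $J$ has $J[W]=L_0$.
\item For any graph $L$ on $W$ with the same degrees as $L_0$, there are injections $\alpha'_i$ on $D_i$ such that the $\alpha'_i(F_i[D_i])$ decompose $(J\sm L_0)\cup L$. Here $\alpha'_i(D_i)=\alpha_i(D_i)$, and $\alpha'_i$ agrees with $\alpha_i$ on every vertex with a neighbour outside $D_i$.
\item $|X_0|=\tO(\omega^2n^2)$. Each vertex of $X_0$ lies in $\tO(1)$ images and each vertex of $W$ in $\tO(\omega n)$. A vertex of $F_i$ outside $D_i$ has at most one neighbour in $\alpha_i^{-1}(W)$.
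\item Any two of the sets $\alpha_i(D_i)$ for $i\le t$ and $N_J(w)$ for $w\in W$ share $\tO(1)$ vertices of $X_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{wire} on a pair $uv$ from $W$, possibly a loop, consists of two new vertices $a,b$, the \emph{outer part} $\{ua,bv\}$ and the \emph{middle part} $\{ab\}$. We use three kinds of kit.
\begin{itemize}
\item For each pair $uv$ with $u\ne v$, an \emph{edge kit} has one new wire on $uv$, and movers $u$ and $b$. It holds $\{uv,ab\}$ if $uv\in L_0$, and $\{ua,bv\}$ otherwise. Swapping the movers exchanges these two states.
\item For each $(e,f)\in E^2$ there are $2h$ \emph{face kits}. Each has four new wires, one on each term of $[e,f]$. In state $+$ it holds the outer parts of the positive terms and the middle parts of the negative terms, and in state $-$ the reverse. Initially $h$ of these kits are in each state.
\item For each pair or loop $uv$, a \emph{node kit} contains all the $O(h^3)$ wires on $uv$. On each wire it holds the part not held by the other kit containing that wire.
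\end{itemize}
In face and node kits the movers are all the vertices $a,b$ of their wires. Two graphs on such a kit differ by a permutation of the movers if all movers have degree one, no edge lies inside $W$, and the degrees in $W$ agree. So a face kit can change state, and a node kit can hold any selection of parts with its initial number of outer parts.

The \emph{terminals} of a kit are the vertices of $W$ on its wires. There are $\tO(\omega^2n^2)$ kits, and each $w$ is a terminal of $\tO(\omega n)$ of them. At least $(n-1)/r^2$ guests have the same degree. We allocate these to the kits one at a time. Say that two guests are \emph{paired} once they have been allocated to the same kit or to kits sharing a wire. When choosing a guest for a kit, we exclude $F_i$ if
\begin{itemize}
\item $W_i$ contains a terminal of this kit, or $F_i$ is already in a kit having one of these terminals, or
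\item $F_i$ is already in at least $\omega n$ kits, or
\item $F_i$ is already paired with a guest of this kit or of a kit sharing a wire with it.
\end{itemize}
This excludes $\tO(\omega n)$ guests, so the allocation can be completed. We build each kit by Lemma \ref{kit}, with its own set $P$ and its own sites, and let $\alpha_i$ be the union of the maps of $F_i$. Then (i) and (iii) hold.

For (iv), two guests become paired at only one step of the allocation, so they share $\tO(1)$ vertices of $X_0$. A neighbour of $w$ in $X_0$ belongs only to kits with terminal $w$, and each guest is in at most one such kit. Common neighbours of $w$ and $w'$ in $X_0$ occur only in the edge kit of $ww'$.

For (ii), switch the edge kits of the pairs on which $L$ and $L_0$ differ. The number of outer parts that they hold on $uv$ changes by $-(L-L_0)(uv)$. Take $c_{ef}$ from Lemma \ref{integer}, and switch $|c_{ef}|$ of the face kits of $(e,f)$ to the state given by the sign of $c_{ef}$. This cancels the change on every pair and loop. So each node kit can be permuted to hold the complementary parts again.
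\end{proof}

\section{Approximate decomposition}\label{sec:approx}

\subsection{Preparing the guests}

Partition the vertices of $K_n$ as $A\cup U\cup W$, with $W$ as above and $|U|=\lceil\mu n\rceil$. Put
\[ m_U=\Big\lfloor\frac{|A||U|}{n-1}\Big\rfloor,\qquad m_W=|A|-\lceil\omega^4n\rceil,\qquad
m_A=\Big\lfloor\frac{|A|^2+|A||U|+|W|m_W}{n-1}\Big\rfloor . \]
Then $|U|-m_U=\Theta(\omega|U|)$ and $|A|-m_A=\Theta(\omega^5n)$.

\medskip\noindent{\bf Patterns.}
Let $s\in[\omega^{-2},2\omega^{-2})$ be a power of two. Split $W$ into \emph{cells} of size $c=|W|/s=\Theta(\omega^3n)$, indexed by $\mathbb F_s$. Let $k=\lceil\log^2n\rceil$ and fix distinct $\lambda_1,\dots,\lambda_{k^2}\in\mathbb F_s$. A \emph{pattern} is a pair $(a,d)\in\mathbb F_s^2$ with $d\ne0$. Its cells are those indexed by $a+\lambda_jd$ for $j\le k^2$, and those with $j\le k$ are \emph{inner}. Greedily assign the guests to patterns so that each pattern has degree sum $(n-1)/(s(s-1))\pm r$. Let $W_i$ be the union of the cells of the pattern of $F_i$, and $R_i$ the union of its inner cells.

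Each cell is in $k^2(s-1)$ patterns and is inner in $k(s-1)$. Two distinct cells are together in at most $k^4$ patterns, and are both inner in at least one. Hence
\begin{equation}\label{cells}
\text{each cell lies in $\tO(\omega^2n)$ of the $W_i$, and any two cells lie in $\tO(\omega c)$ of them.}
\end{equation}

\medskip\noindent{\bf Stars and spare vertices.}
In each $F_i$ choose $m_U$ sites as \emph{centres}. A centre and its neighbours, called \emph{leaves}, form a \emph{star}; the leaves may be adjacent to each other. Choose also a set $Z_i$ of exactly $kc+(|A|-m_A)+(|U|-m_U)$ vertices, consisting of \emph{balls} of radius three about new sites and part of one more such ball. We will embed $Z_i$ last. The \emph{boundary} of $F_i$ consists of the vertices outside $Z_i$ and the stars that have a neighbour in one of them. It has size at most $3rkc$.

Greedily map each boundary injectively into $W_i\sm R_i$, subject to two rules. First, two boundary vertices at distance at most two in $F_i$ go to different cells, and to a pair not yet used in this way by any guest. Second, a neighbour of a leaf does not go to a vertex that already carries at least $\sqrt\mu\,n$ such neighbours. By \eqref{cells} the rules exclude at most $2r^2c+\tO(\sqrt\mu\,n)$ of the $(k^2-k)c$ positions, so this is possible. Let $G_0$ be the graph formed by the images of the edges within boundaries. It has no edge inside a cell.

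\medskip\noindent{\bf Absorber and fillers.}
For $w\in W$, let $e_w$ be $\sum_{i:w\in R_i}r_i$ plus the number of guest edges that join a boundary vertex on $w$ to a boundary vertex or a vertex of some $Z_i$. The numbers $e_w-|U|-\lceil\omega^4n\rceil$ lie between $\omega^2n$ and $\tO(\omega^2n)$. Add $1$ to one of them if their sum is odd. The square of the largest is much less than $|W|$ times the smallest, so by the Erd\H os--Gallai theorem they are the degrees of a graph on $W$. Let $L_0$ be its complement, and apply Lemma \ref{absorber}. For each $w\in W\sm R_i$ still unused by $F_i$, map a new site of $F_i$ to $w$.

\medskip\noindent{\bf The systems.}
Take the disjoint union of the graphs $F_i-Z_i$, and identify the vertices that have been mapped to the same vertex of $W\cup X_0$. The vertices outside $W$ are our items, and $H$ is the graph that they induce. The centres form $X_U$ and the other items form $X_A$. An item lies at hub $i$ if it contains a vertex of $F_i$, and at anchor $w\in W$ if it is adjacent to $w$. Note that each star is a component of $H$.

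Each hub has $m_A$ items in $X_A$ and $m_U$ in $X_U$. Anchor $w$ has $n-1-e_w-d_{L_0}(w)=m_W$ items, except that one anchor may have one fewer. Counting degrees gives
\begin{equation}\label{edges}
e_H(X_A,X_U)=(n-1)m_U=|A||U|+O(n),\qquad 2e_H(X_A)=|A|^2+O(n).
\end{equation}
By Lemma \ref{absorber} and the first rule for boundaries,
\begin{equation}\label{codeg}
\text{any two points have $\tO(1)$ items in common.}
\end{equation}

Take colour sets $A^+$ and $U^+$ whose sizes are divisible by $N$ and exceed $|A|$ and $|U|$ by between $\eta n$ and $2\eta n$. Add blanks, each at a single point, until each point has $|A^+|$ items in $X_A$ and each hub has $|U^+|$ items in $X_U$. Designate an item other than a blank as plain or linked whenever its points allow this. All other items are special.

A special item is a blank, lies in $X_0$, or is adjacent to a boundary. So there are $\tO(\omega^2n^2)$ special items, and Definition \ref{def:system}.i holds by Lemma \ref{absorber}.iii and \eqref{cells}. To satisfy Definition \ref{def:system}.iii, we distribute the special items of $X_A$ among $\tO(\omega n)$ extra anchors, with at most $\omega n$ at each. We are then in Setting \ref{set} with colour sets $A^+$ and $U^+$. We forget the extra anchors once Theorem \ref{approx} has been applied.

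\subsection{Removing the collisions}

Suppose that the guests are partly embedded. For $v\in A\cup U$, let $I_v$ be the set of $i$ such that $F_i$ has no vertex on $v$, and let $N_v$ be the set of $w\in W$ such that $vw$ is not covered. We call the points of $I_v\cup N_v$ \emph{vacant} at $v$. Put
\[ \beta_v=1-m_A/|A^+|,\quad \gamma_v=1-m_W/|A^+|\quad(v\in A),\qquad
\beta_v=1-m_U/|U^+|,\quad \gamma_v=1\quad(v\in U). \]
Thus $\beta_v=\Omega(\omega^5)$ and $\gamma_v=\Omega(\omega^4)$.

\begin{lemma}\label{clean}
After deleting the blanks and some stars, we can map the remaining items to $A\cup U$ so that each guest is mapped injectively, no pair meeting $A\cup U$ is covered twice, and the following hold for all distinct $v,v'\in A\cup U$ and all cells $\Gamma$.
\begin{enumerate}
\item $v$ is in $\tO(\mu n)$ uncovered pairs inside $A\cup U$.
\item $|I_v\cap I_{v'}|\ge\omega^{11}n$ and $|N_v\cap N_{v'}\cap\Gamma|=\Omega(\omega^{11}n)$.
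\item The guests in $I_v$ with any given pattern have degree sum $\beta_v(n-1)/(s(s-1))+\tO(\mu n)$.
\item $|N_v\cap T|=\gamma_v|T|+\tO(\mu n)$ for $T=\Gamma$ and for $T=\Gamma\cap N_{G_0}(w)$ with $w\in W$.
\item Any two points are both vacant at only $O(\omega^8n)$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the random colouring $\sigma$ of Theorem \ref{approx}. For the moment, regard a point as vacant at a colour if no item other than a blank has that colour at that point. Vacancies are determined by the colouring of the blanks, so they have the same law as under $\pi$. By Lemma \ref{conc}.ii, whp (iii) and (iv) hold for all colours. Applying that lemma a second time, with weights depending on $C_v$, whp
\[ |I_v\cap I_{v'}|=\beta_v\beta_{v'}t+O(n^{.6}),\qquad |N_v\cap N_{v'}\cap\Gamma|=\gamma_v\gamma_{v'}c+O(n^{.6}). \]
Each point has $O(\omega^4n)$ blanks. So by Lemma \ref{spread}.iii, the expected number of sets of $j=\lceil\log^2n\rceil$ colours in $A^+$ with blanks at two given points is at most $O(\omega^8n)^j/j!$. Hence (v) holds whp.

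By \eqref{edges} and Lemma \ref{conc}.ii, whp each class meets at least $|A|-\mu n$ edges of $H$. By Lemma \ref{spread}.iii, on average $\tO(n)$ pairs of items at distance two in $H$ have the same colour. Using Markov's inequality, we fix an outcome with all these properties and with defect $\tO(\delta n^2)$.

Call a partial colouring \emph{sound} if it is proper, coloured items at distance two have different colours, and the edges with both ends coloured receive distinct pairs. We obtain a sound partial colouring by uncolouring $\tO(\delta n^2)$ items, none of them blanks. We complete it in three steps.

\medskip\noindent{\bf Balancing the points.}
Let $z(p)$ be the number of uncoloured items of $X_A$ at a point $p$, and call $p$ \emph{heavy} if $z(p)\ge\eta n$. While some $z(p)>2\eta n$, we will colour an item at $p$ and uncolour $\tO(1)$ items, none of which is an item of $X_A$ at a heavy point. Each such move decreases $\sum_p\max(z(p)-\lfloor2\eta n\rfloor,0)$. So there are $\tO(\delta n^2)$ moves, and at all times there are $\tO(\delta n/\eta)=\tO(\eta^2n)$ heavy points.

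To make a move, note that $p$ has been heavy throughout, so none of its blanks is uncoloured. By \eqref{codeg}, some uncoloured $x\in X_A$ at $p$ lies at no other heavy point. Give $x$ a colour $a\in A^+$ that is unused at $p$ and on the items at distance two from $x$. Uncolour the other items of colour $a$ at points of $x$. For each coloured neighbour $y$ of $x$, if another edge covers the pair $\{a,\sigma(y)\}$, uncolour its end of colour $\sigma(y)$. The result is sound.

Each heavy point is affected by the first kind of uncolouring for $\tO(1)$ values of $a$, by \eqref{codeg}. It is affected by the second kind for $\tO(1)$ values, as it has at most one item of each colour $\sigma(y)$. More than $2\eta n$ colours are unused at $p$, so a suitable $a$ exists.

\medskip\noindent{\bf Discarding colours.}
Call an item \emph{disturbed} if it has ever been uncoloured. Charge it to the original and present colours of itself and its neighbours. The total charge is $\tO(\delta n^2)$, so fewer than $\eta n$ colours have charge above $\eta n$. Discard these colours, and arbitrary others, until $|A|$ colours of $A^+$ and $|U|$ colours of $U^+$ remain. Identify the remaining colours with $A$ and $U$, and uncolour the items of discarded colours.

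Now every $z(p)\le4\eta n$. Each class differs from the original in at most $\eta n$ items. It sends $\tO(\eta n)$ edges to uncoloured items, as by soundness it sent at most one edge to each discarded class.

\medskip\noindent{\bf Moving items to $U$.}
Delete the blanks and every star with an uncoloured item. Call the remaining uncoloured items \emph{migrants}; there are $O(\eta n^2)$ of them. We give each migrant $x$ in turn a colour $u\in U$. We exclude $u$ if
\begin{itemize}
\item it already has at least $\mu^{3/2}n$ migrants, or
\item it has a migrant that shares a point with $x$ or is at distance two from $x$, or
\item for some coloured neighbour $y$ of $x$, the pair $\{u,\sigma(y)\}$ is covered by an edge at a migrant.
\end{itemize}
This excludes $\tO(\mu^{3/2}n)<|U|$ colours. After choosing $u$, we delete the $\tO(1)$ stars with centre on $u$ that share a hub with $x$ or cover one of the pairs $\{u,\sigma(y)\}$. At the end, each guest is mapped injectively and no pair meeting $A\cup U$ is covered twice.

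\medskip
In this last step, each class in $U$ gained or lost $\tO(\mu^{3/2}n)$ items other than blanks. A class in $A$ lost only blanks and leaves, and by soundness it had at most $|U|+\tO(\eta n)$ leaves. So, ignoring blanks, each final class differs from the original in $\tO(\mu n)$ items. This gives (i) to (iv).

Blanks were never recoloured. So the number of vertices of $A$ at which a point $p$ has become vacant is at most $4\eta n$ plus the number of leaves at $p$. This is $\tO(\sqrt\mu\,n)$, using the second rule for boundaries when $p$ is an anchor. As $|U|<\omega^8n$, (v) follows.
\end{proof}

\section{Exact decomposition}\label{sec:exact}

In this section we ignore the edges of $L_0$: a pair inside $W$ counts as \emph{used} only if it is covered by a guest edge outside the absorber. At present the used pairs form $G_0$.

\begin{lemma}\label{exact}
The partial embeddings of Lemma \ref{clean} extend to bijections from each $V(F_i)$ to $V(K_n)$ such that each pair meeting $A\cup U$ is covered exactly once and no pair inside $W$ is used twice.
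\end{lemma}

\begin{proof}
The unembedded vertices of $F_i$ are those of $Z_i$ and of its deleted stars. Their embedded neighbours lie in $W_i\sm R_i$. The free positions for $F_i$ consist of $R_i$ and $O(\omega^5n)$ vertices of $A\cup U$. There are many more balls in $Z_i$ than free positions in $A\cup U$, so we never run out of balls below. All pairs that $F_i$ uses inside $W$ will lie in $W_i$. By \eqref{cells}, at all times
\begin{equation}\label{used}
\text{each $w\in W$ is in $\tO(\omega c)$ used pairs with each cell other than its own.}
\end{equation}
We update $I_v$ and $N_v$ as we go.

\medskip\noindent{\bf Pairs inside $A\cup U$.}
Consider the $\tO(\mu n^2)$ uncovered pairs $vv'$ in turn. Choose $i\in I_v\cap I_{v'}$ that has been chosen fewer than $\sqrt\mu\,n$ times. Take the site $x$ of a new ball of $F_i$ and a neighbour $y$ of $x$, and map them to $v$ and $v'$. Fix a cell $\Gamma\sub R_i$, and map the other neighbours of $x$ and $y$ one by one into $N_v\cap N_{v'}\cap\Gamma$. We avoid positions occupied by $F_i$, positions chosen at least $\sqrt\mu\,n$ times in this step, and positions that form a used pair with an earlier vertex of this ball.

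The sets $I_v$ and $N_v$ lose $\tO(\mu n)$ elements in this step, and $G_0$ has no edge inside $\Gamma$. So each choice loses $\tO(\sqrt\mu\,n)=\tO(\omega^{12}n)$ options, and is possible by Lemma \ref{clean}.ii. Properties (iii) to (v) of that lemma still hold afterwards.

\medskip\noindent{\bf Pairs between $A\cup U$ and $W$.}
Let $v\in A\cup U$. Every guest vertex on $v$ has all its edges embedded, and $\sum_ir_i=n-1$. Therefore $|N_v|=\sum_{i\in I_v}r_i$. For each $i\in I_v$ we will map the site of a new ball of $F_i$ to $v$. Call the neighbours of these sites the \emph{tips} of $v$. We must map them bijectively to $N_v$.

First we assign each tip to an inner cell of its guest, so that each cell $\Gamma$ receives $|N_v\cap\Gamma|$ tips. Consider the bipartite graph joining each pattern to its inner cells, which is connected and biregular. Put weight $\lfloor|N_v|/(ks(s-1))\rfloor\ge\omega^{10}n$ on each edge. By (iii) and (iv) of Lemma \ref{clean}, the weight at each pattern or cell is within $\tO(\mu n)$ of the number of tips that it must send or receive. These errors total $\tO(s^2\mu n)=\tO(\omega^{20}n)$. Correcting them along a spanning tree leaves nonnegative integer weights, which give the assignment.

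Now, independently for all $v$ and $\Gamma$, take a uniformly random bijection from the tips of $v$ assigned to $\Gamma$ onto $N_v\cap\Gamma$. These sets have size at least $\gamma_vc/2=\Omega(\omega^7n)$. We apply Lemma \ref{lll} to the following bad events, with all positions specified:
\begin{itemize}
\item[(a)] a tip goes to a position already occupied by its guest,
\item[(b)] two tips of the same guest go to the same position,
\item[(c)] two adjacent tips go to a used pair,
\item[(d)] two edges between tips go to the same pair.
\end{itemize}
The events of type (a) mentioning a given element have total probability $\tO(\sqrt\mu/\omega^7)=o(1)$. For the other types, it suffices to condition on a tip $x$ of $v$ going to $w$, and to show that the events including this assignment have total conditional probability $o(1)$.

For (b), the hub of $x$ and the anchor $w$ are both vacant at $O(\omega^8n)$ vertices by Lemma \ref{clean}.v. So the total is $\tO(\omega^8/\omega^7)$. For (c), by \eqref{used} and Lemma \ref{clean}.iv, $w$ forms used pairs with at most $\tO(\gamma_v\omega c+\sqrt\mu\,n)$ vertices of any $N_v\cap\Gamma$. So the total is $\tO(\omega)$. For (d), fix one of the at most $r$ tips adjacent to $x$ and condition on its position $w'$. There are $O(\omega^8n)$ other vertices at which $w$ and $w'$ are vacant. For each of them, the tips going to $w$ and $w'$ are adjacent with probability $\tO(1/(\omega^7n))$. So the total is again $\tO(\omega)$, and Lemma \ref{lll} applies.

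\medskip\noindent{\bf The remaining vertices.}
Now every pair meeting $A\cup U$ is covered exactly once, and each $F_i$ occupies every position outside $R_i$. So it has as many unembedded vertices as free positions in $R_i$, and this number is at least $kc/2$. All embedded neighbours of these vertices lie in $W_i$. By \eqref{used}, the used pairs inside $W_i$ always have maximum degree at most $2c$. We finish each guest in turn by Lemma \ref{pack} with $d=2c$, forbidding a position for a vertex if it forms a used pair with the position of an embedded neighbour.
\end{proof}

\section{The proofs}

\subsection{Proof of Theorem \ref{main}}

Prepare the guests as in section \ref{sec:approx} and apply Lemmas \ref{clean} and \ref{exact}. Let $G_W$ be the graph of used pairs inside $W$. Each $w\in W$ meets $\sum_ir_i=n-1$ guest edges, of which exactly $|A|+|U|$ leave $W$. Hence
\[ d_{G_W}(w)+d_{L_0}(w)=|W|-1, \]
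so the complement $L$ of $G_W$ in $W$ has the same degrees as $L_0$.

On $D_i$ the embedding of $F_i$ is $\sigma\circ\alpha_i$, where $\sigma$ is the map of Lemma \ref{clean} extended by the identity on $W$. Replace it by $\sigma\circ\alpha'_i$, with $\alpha'_i$ as in Lemma \ref{absorber}.ii. Each guest is still mapped bijectively, and its edges not inside $D_i$ do not move. The absorber covers the same pairs as before, except that $L_0$ is replaced by $L$. Every edge of $K_n$ is now covered exactly once. \qed

\subsection{Proof of Theorem \ref{upper}}

Let $d$ be the largest even integer at most $(2+\eps)\log n$, and let $k=\lfloor(n-1)/d\rfloor$. By a theorem of McKay \cite{Mc}, the number of $d$-regular graphs on $n$ labelled vertices is
\[ R=\frac{(dn)!\;e^{-O(d^2)}}{(dn/2)!\,2^{dn/2}\,(d!)^n}=\exp\Big(\frac{dn}2\big(\log(n/d)+1-o(1)\big)\Big). \]
Suppose that every $k$-tuple of such graphs has edge-disjoint copies in $K_n$. Then each tuple is determined by $k$ permutations and a colouring of the edges of $K_n$ with $k+1$ colours, so $R^k\le(n!)^k(k+1)^{n^2/2}$. Taking logarithms and dividing by $n^2/2$ gives
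\[ \log(n/d)+1\le\frac{2\log n}d+\log(n/d)+o(1), \]
which is false. So some $k$-tuple has no edge-disjoint copies in $K_n$. Complete it by any regular graph of degree $n-1-kd$, which exists because this number is even when $n$ is odd. \qed

\section{Concluding remarks}

Let $r^*(n)$ be the largest $r$ such that $K_n$ decomposes into every family of regular spanning graphs with degrees at most $r$ and degree sum $n-1$. We have shown that
\[ (1-o(1))\log n\le r^*(n)\le(2+o(1))\log n . \]
We have not determined the constant, and we conjecture that it is $2$. The factor of two is lost in one place. On average a guest vertex is responsible for $r/2$ edges, but a vertex in one of our last batches is responsible for almost all $r$ of its edges. Closing the gap seems to require choosing many batches at once.

Our use of Kempe chains relies on the symmetry between the host vertices. It would be interesting to extend Theorem \ref{main}, with logarithmic degrees, to the quasirandom graphs and digraphs considered in \cite{KS}. This would need a notion of quasirandomness that controls the common neighbourhoods of logarithmically many vertices.

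\end{document}
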